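\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\rP}{\mathrm{P}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Extinction times and scaling limits of family trees\\ for branching processes with overlapping generations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a critical or subcritical branching process with overlapping generations and an arbitrary life law. We show that every quantile of its extinction time is given, up to absolute constants, by an explicit variational formula. No further moment, regularity or independence assumption is made on the life law. The formula leads to a necessary and sufficient condition for the family trees of many progenitors to be tight in the Gromov--Hausdorff--Prokhorov topology, to a description of all their limits, and to an extension of Grey's criterion. For a fixed life law in a domain of attraction we find the exact asymptotics of the survival probability. The constant is the root of one scalar equation, also when the mean generation length is infinite and longevity remains correlated with fertility in the limit.
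\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that every member of a population lives for one unit of time and is then replaced by $N$ daughters, where
\begin{equation}\label{crit}
\rE(N)=1,\qquad \mathrm{Var}(N)=2b,\qquad 0<b<\infty .
\end{equation}
Three classical results describe this Galton--Watson process on the time scale $n$. The descendants of $n$ progenitors, counted in units of $n$, follow Feller's diffusion. A single family survives until time $n$ with probability asymptotic to $(bn)^{-1}$, which is Kolmogorov's estimate. Finally, the family trees of the $n$ progenitors converge to a Brownian forest \cite{Al,DL}.

Sagitov \cite{S21} carried the first result over to a wide class of population counts in processes with overlapping generations. The present paper deals with the other two, for the general, or Crump--Mode--Jagers, model:
\begin{description}
\item[] (A) the lives of different individuals are independent and identically distributed;
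\item[] (B) a life consists of a length $L$ and of finitely many ages at childbearing,
\[0\le\tau_1\le\ldots\le\tau_N\le L<\infty .\]
\end{description}
Time may be discrete or continuous. In \cite{S21} it is assumed that $\mathrm{Var}(N)$ and the mean generation length
\begin{equation}\label{a}
a=\rE(\tau_1+\ldots+\tau_N)
\end{equation}
are finite. Our only standing assumption is that a family is almost surely finite, that is,
\begin{equation}\label{stand}
\rE(N)\le1,\qquad \rP(N=0)>0 .
\end{equation}

Let $T$ be the time of the last death in the family of one progenitor born at time zero. Its survival probability and its quantiles are
\[Q(t):=\rP(T>t),\qquad H(q):=\inf\{t\ge0:Q(t)\le q\},\quad 0<q\le1 .\]
We express $H$ through the law of a single life. Put $\Psi(q):=\rE(1-q)^N-1+q$. For $0<q<1$, retain each daughter independently with probability $q$, and let $\sigma_q$ be the mother's age at the last retained birth, or $0$ if none is retained. Put $\sigma_1:=L$. Define
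\begin{align}
w(q)&:=\inf\{s>0:\rE(\sigma_q\wedge s)\le s\Psi(q)\},&&0<q<1,\label{w}\\
J(q,r)&:=\inf\{s>0:\rP(\sigma_r>s)\le\Psi(q)\},&&0<q\le r\le1,\label{J}\\
V(q)&:=\int_q^1w(r)\frac{dr}r+\sup\sum_{i=1}^kJ(q_{i-1},q_i),&&0<q<1.\label{V}
\end{align}
The supremum is over all \emph{chains} $q\le q_0<\ldots<q_k\le1$, $k\ge0$, with $q_i\ge2q_{i-1}$. For $q\ge1$ put $V(q):=0$. Theorem \ref{T1} states that for \emph{every} life law satisfying \eqref{stand},
\[\tfrac1{40}\,V(32q)\le H(q)\le720\,V(2^{-16}q),\qquad 0<q<1 .\]
Informally, a population of size $1/q$ uses up about $1/\Psi(q)$ lives before it is halved. The short steps between generations then add up to the \emph{walking time} $w(q)$. Exceptionally late births may restart the population with size $1/r$ after a \emph{jump} of length $J(q,r)$. The extinction time is set by the best sequence of such restarts.

Since the constants are absolute, the estimate applies to life laws varying with the number $n$ of progenitors. Theorem \ref{T2} gives a necessary and sufficient condition for tightness of the forest $\cF_n$ of the $n$ family trees, in which distance is measured in units of time, and identifies its limits. Theorem \ref{T3} determines exactly which limits occur. Theorem \ref{T4} gives the exact asymptotics of $Q$ for a fixed life law. The theorems are stated and proved in Section \ref{sec:main}. Here are two of their consequences. In both, the distances in $\cF_n$ are divided by $n$.

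\begin{corollary}\label{C1}
Assume \eqref{crit} and $0<a<\infty$, and give each individual the mass $n^{-2}$. The forests $\cF_n$ are tight if and only if $t^2\rP(L>t)$ is bounded. They converge to the same Brownian forest as for the Galton--Watson process with generation length $a$ if and only if $t^2\rP(L>t)\to0$ as $t\to\infty$.
\end{corollary}

\begin{corollary}\label{C2}
Let the ages at childbearing be those epochs of a renewal process, with mean spacing $m\in(0,\infty)$, that do not exceed an independent life length $L$. Assume that $\rE(N)=1$ and that $\rP(L>t)$ varies regularly with index $-\alpha$, where $1<\alpha<2$. Give each individual the mass $\rP(L>n)$. Then the forests $\cF_n$ converge in law, and
\[tQ(t)\to(\alpha-1)m,\qquad t\to\infty .\]
\end{corollary}

We now compare these results with earlier work and indicate what is left open.
\begin{enumerate}
\item The survival probability of critical age-dependent processes was studied by Goldstein \cite{Go}, Holte \cite{Ho}, Vatutin \cite{Va}, Topchii \cite{T84,T87} and Sagitov \cite{S95,S23}, among others. In particular, under \eqref{crit}, $a<\infty$ and $t^2\rP(L>t)\to d$, the product $tQ(t)$ tends to the positive root of $bh^2=ah+d$; see \cite{T87,S23}. This is a special case of the equation in Theorem \ref{T4}. To our knowledge, all earlier estimates require moment or regularity assumptions. The same is true of related work on the maximum of a critical branching random walk \cite{LS,Le}.

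\item The limits of Galton--Watson forests are the L\'evy forests of \cite{DL}, which are compact under Grey's condition \cite{Gr}. For trees with edge lengths and finite variance, de Raph\'elis \cite{dR} proved convergence to the Brownian forest. In our setting his assumptions include $t^2\rE\#\{i:\tau_i>t\}\to0$, in addition to the condition of Corollary \ref{C1}. The long thin branches created by heavy tails were described in \cite{JM}.

\item Schertzer and Simatos \cite{SS1,SS2} studied Crump--Mode--Jagers forests whose chronology is asymptotically proportional to, or asymptotically independent of, the genealogy. They asked for general results in the remaining, dependent case. Particular dependent models are the splitting trees of \cite{La} and, in a self-similar setting, the decorated stable trees of \cite{SSS}. Theorems \ref{T2} and \ref{T3} answer the question for compact limits, with arbitrary dependence. Corollary \ref{C2} treats the example singled out in \cite{SS2}.

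\item Continuous state limits for the population size of age-dependent processes go back to \cite{S94,KS}, and limits of their reduced trees were considered in \cite{S97}. We take from \cite{DL,DW} the idea of approximating a continuum tree by the Galton--Watson subtrees spanned by random marks.

\item In its form, Theorem \ref{T1} is a branching counterpart of the universal quantile bounds for sums of independent variables \cite{HM,KN}. Sums of quantiles along rapidly changing population sizes also appear in the explosion criterion of \cite{ADGO}.

\item We do not treat contour processes or non-compact limits. We also leave open whether the limiting forest determines the parameters from which it is constructed. The constants in Theorem \ref{T1} have not been optimised.
\end{enumerate}

\subsection*{Notational agreements}
\begin{enumerate}
\item The maximum of an empty set is $0$. For a measure $\mu$ on $[0,\infty)$, we write $|\mu|$ for its mass and $\bar\mu:=\int s\,\mu(ds)$.
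\item A subscript $n$, as in $\rE_n$, $Q_n$ or $V_n$, refers to the $n$-th member $\rP_n$ of a sequence of life laws. Except in Theorem \ref{T4} and the corollaries, $n$ may run through any infinite set of integers greater than one.
\item We put $e_2(x):=e^{-x}-1+x$. The letters $c$ and $C$ denote positive constants whose values may change.
\end{enumerate}

\section{Thinned lives}

Give the daughters independent labels $U_1,U_2,\ldots$, uniform on $(0,1)$ and independent of the mother's life. For $0<q<1$, the ages at the retained births form the point measure
\[\eta_q:=\sum\nolimits_{i=1}^N1_{\{U_i\le q\}}\delta_{\tau_i},\]
and $\sigma_q$ is its largest point. Put $G_q(s):=\rP(\sigma_q>s)$ for $0<q\le1$.

\subsection{The number of retained daughters}

We have $\Psi(0)=0$ and $\Psi(1)=\rP(N=0)>0$. The derivative $\Psi'(q)=1-\rE(N(1-q)^{N-1})$ is non-negative, non-decreasing and concave. Hence $\Psi(q)\le q\Psi'(q)\le2\Psi(q)$, and
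\begin{equation}\label{dbl}
0<\Psi(q)\le q,\qquad x\Psi(q)\le\Psi(xq)\le x^2\Psi(q),\qquad 0<q\le1,\quad 1\le x\le1/q .
\end{equation}
For $0<q<1$ and $f\ge0$,
\begin{gather}
\rE\big(f(\sigma_q);|\eta_q|=1\big)=q\,\rE\Big((1-q)^{N-1}\sum\nolimits_{i=1}^Nf(\tau_i)\Big),\label{one}\\
\rP(|\eta_q|\ge1)=q-\Psi(q),\qquad \rP(|\eta_q|\ge2)=q\Psi'(q)-\Psi(q)\le\Psi(q).\label{two}
\end{gather}
The convex function $k\mapsto(1-q)^k-1+qk$ vanishes at $0$ and $1$. For $q\le1/2$, its value at $1/q$ is at least $1/4$. Its expectation at $k=N$ is at most $\Psi(q)$, so
\begin{equation}\label{big}
\rP(N>1/q)\le4\Psi(q),\qquad 0<q\le1/2 .
\end{equation}

\subsection{Walking times and jumps}

The function $G_r$ is right-continuous, and $s^{-1}\rE(\sigma_q\wedge s)$ is continuous in $s>0$. Both decrease to zero. Thus $w$ and $J$ are finite, and
\begin{equation}\label{use}
\rE(\sigma_q\wedge s)\le(s\vee w(q))\Psi(q)\ \text{ for }s>0,\qquad G_r(s)\le\Psi(q)\ \text{ for }s\ge J(q,r).
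\end{equation}

\begin{lemma}\label{mono}
\textup{(a)} The function $w$ is non-increasing. The function $J(q,r)$ is non-increasing in $q$ and non-decreasing in $r$. If $r<1$ and $0<x\le1$, then $J(q,r)\le J(xq,xr)$.

\textup{(b)} If $q\le r\le1$, then $V(q)-V(r)\ge\int_q^rw(x)x^{-1}dx$. If $2q\le r\le1$, then also $V(q)-V(r)\ge J(q,r)$.

\textup{(c)} If $0<q<1$, then $V(q)\le V(2q)+w(q)+J(q,1)$. In particular, $V$ is finite.
\end{lemma}

\begin{proof}
For $r<1$ we have $G_r(s)=1-\rE(1-r)^{\#\{i:\tau_i>s\}}\le G_1(s)$. This expression is increasing and concave in $r$. Hence $G_{xr}\ge xG_r$, whereas $\Psi(xq)\le x\Psi(q)$. This gives (a). The first part of (b) is immediate. For the second, add the point $q$ to a chain in $[r,1]$ and use (a). For (c), remove the first point of a chain in $[q,1]$.
\end{proof}

\section{The extinction equation}

\subsection{Derivation and a comparison principle}

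Let $T_1,T_2,\ldots$ be the durations of the daughters' families. They are independent copies of $T$, and
\[T=L\vee\max_{i\le N}(\tau_i+T_i)\ \ge\ T^*:=\max_{i\le N}T_i .\]
Since $\rP(T^*>t)=Q(t)-\Psi(Q(t))$, we obtain the \emph{extinction equation}
\begin{equation}\label{ext}
\Psi(Q(t))=\rP(T^*\le t<T),\qquad t\ge0 .
\end{equation}

\begin{lemma}\label{comp}
Let $X_1,X_2,\ldots$ be independent non-negative variables with a common tail $f(t)=\rP(X_i>t)$, independent of the life. Suppose that
\begin{equation}\label{super}
\rP\Big(\max_{i\le N}X_i\le t<L\vee\max_{i\le N}(\tau_i+X_i)\Big)\le\Psi(f(t))
\end{equation}
for all $t\in[0,t_0]$ with $f(t)<1$. Then $Q\le f$ on $[0,t_0]$.
\end{lemma}

\begin{proof}
Adding $\rP(\max_{i\le N}X_i>t)=f(t)-\Psi(f(t))$ to \eqref{super} gives
\[1-\rE\Big(1_{\{L\le t\}}\prod\nolimits_{i=1}^N(1-f(t-\tau_i))\Big)\le f(t),\qquad 0\le t\le t_0,\]
the case $f(t)=1$ being trivial. The left side defines a monotone operator on functions from $[0,t_0]$ to $[0,1]$. Its $k$-th iterate, started from zero, is the probability that a member of the first $k$ generations dies after time $t$. These iterates stay below $f$ and increase to $Q$.
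\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{low}
For $0<q<1$, we have $V(q)\le40H(q/32)$.
\end{proposition}

\begin{proof}
We may take $T_i=H(U_i)$. We first show that
\begin{equation}\label{JH}
J(q,r)\le H(q/16)-H(r),\qquad q\le r\le1 .
\end{equation}
Put $x=q/16$ and $s=H(x)-H(r)$. If $\sigma_r>s$, then $T>H(x)$. This includes the case $r=1$, because $H(1)=0$. If all $N$ labels exceed $x$, then $T^*\le H(x)$. By \eqref{ext}, the intersection of these two events has probability at most $\Psi(x)$.

Condition on a life with $N\le1/x$. All labels exceed $x$ with probability at least $1/4$. Given this, each label is at most $r$ with probability $(r-x)/(1-x)\ge r/2$. By concavity, this extra conditioning reduces the probability of $\{\sigma_r>s\}$ by a factor of at most two. Using \eqref{big} for the other lives, we get
\[G_r(s)\le8\Psi(x)+4\Psi(x)\le\Psi(q),\]
which proves \eqref{JH}. In a chain, $q_{i+4}/16\ge q_i$. We may therefore telescope \eqref{JH} over each residue class of $i$ modulo $5$. The supremum in \eqref{V} is thus at most $5H(q/16)$.

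Next let $0<r<1$ and $s>H(r/32)-H(r)$. Suppose that exactly one label is at most $r$, and that this label exceeds $r/2$. Then $H(r)\le T^*\le H(r)+s$ and $T\ge T^*+\sigma_r$. Integrating \eqref{ext} over $[H(r),H(r)+2s]$ therefore gives
\[2s\Psi(r)\ge\tfrac12\rE(\sigma_r\wedge s;|\eta_r|=1).\]
By \eqref{two}, it follows that $\rE(\sigma_r\wedge s)\le5s\Psi(r)$. By \eqref{JH}, we also have $G_r(s)\le\Psi(r/2)\le\Psi(r)/2$. Hence
\[\rE(\sigma_r\wedge10s)\le\rE(\sigma_r\wedge s)+9sG_r(s)\le10s\Psi(r).\]
Thus $w(r)\le10(H(r/32)-H(r))$, and
\[\int_q^1w(r)\frac{dr}r\le10\int_{q/32}^qH(r)\frac{dr}r\le35H(q/32).\qedhere\]
\end{proof}

\subsection{The upper bound}

The function $V$ controls the jumps to any one population size. In \eqref{super}, however, we have to add up the jumps to all sizes. We make this sum converge by smoothing $V$ with a Stieltjes transform, which costs only a constant factor.

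\begin{proposition}\label{up}
For $0<q<1$, we have $H(q)\le720V(2^{-16}q)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the comparison variable.} Put
\[r_y:=\min(1,2^{y-16}q),\quad 0\le y\le\infty,\qquad Y:=16+\log_2(1/q),\]
and fix any $V_0>V(r_0)$. Take the Stieltjes measure of the monotone function $y\mapsto-V(r_y)$ on $[0,Y]$, including the jumps at the end points, and add a multiple of Lebesgue measure. This gives a measure $m$ on $[0,Y]$ of mass $V_0$, which charges every non-degenerate subinterval and satisfies
\begin{equation}\label{m}
m[y,x]\ge V(r_y)-V(r_x),\qquad 0\le y\le x\le\infty .
\end{equation}
Define
\[W(y):=360\int\frac z{y+z}\,(m+V_0\delta_1)(dz),\quad y>0,\qquad W(0):=W(0+).\]
This function is continuous and strictly decreasing, with $W(0)\le720V_0$ and $W(\infty)=0$.

Give the $i$-th daughter the \emph{level} $x_i:=0\vee\log_2(U_i/r_0)$, and put $X_i:=W(x_i)$. The tail $f$ of $X_i$ equals $1$ on $[0,W(Y)]$, and $f(W(y))=r_y$ for $0<y\le Y$. We shall verify \eqref{super} with $t_0=W(16)$. Lemma \ref{comp} then gives $Q(W(16))\le q$, so that $H(q)\le720V_0$. Letting $V_0\downarrow V(r_0)$ proves the proposition.

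Fix $t=W(y)$ with $16\le y<Y$, and put $r=r_y<1$. For $x\ge y$, let
\begin{equation}\label{D}
D(x):=W(y)-W(x)=360\int\frac z{y+z}\cdot\frac{x-y}{x+z}\,(m+V_0\delta_1)(dz).
\end{equation}
The event in \eqref{super} is contained in the union of
\begin{align*}
B_1&:=\{\text{all levels are at least $y$, and $\tau_i>D(x_i)$ for some $i$ with }x_i\le9y/8\},\\
B_2&:=\{L>D(\infty)\text{, or $\tau_i>D(x_i)$ for some $i$ with }x_i>9y/8\}.
\end{align*}
We show that each of them has probability at most $\Psi(r)/2$.

\emph{Step 2: nearby levels.} Put $s:=3m[y/4,y]/y>0$. By \eqref{m} and Lemma \ref{mono}, we have $m[y/4,y]\ge\frac34(\ln2)\,y\,w(r)$, so $s\ge w(r)$. For $1\le h\le y/4$ and $y/2\le z\le y$, the same lemma gives
\[J(r_{y-h},r_y)\le J(r_{z-h},r_z)\le m[z-h,z].\]
The average of the right side over $z\in[y/2,y]$ is at most $2h\,m[y/4,y]/y\le hs$. By \eqref{use} and \eqref{dbl},
\begin{equation}\label{tail}
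\int_0^1G_r(hs)dh\le\Psi(r),\qquad G_r(hs)\le2^{-h}\Psi(r)\quad\text{for }1\le h\le y/4 .
\end{equation}

Let $y\le x\le9y/8$. Restricting \eqref{D} to $z\in[y/4,y]$, where $z/(y+z)\ge1/5$ and $x+z\le3y$, we find $D(x)\ge8s(x-y)$. Put $\varphi(\tau):=\frac18\min(\tau/s,y)$. On $B_1$, some label satisfies $r\le U_i\le r2^{\varphi(\tau_i)}$ and all the others are at least $r$. By \eqref{one},
\[\rP(B_1)\le r\,\rE\Big((1-r)^{N-1}\sum_{i=1}^N(2^{\varphi(\tau_i)}-1)\Big)\le\rE(2^{\varphi(\sigma_r)}-1)=\frac{\ln2}8\int_0^y2^{h/8}G_r(hs)dh .\]
By \eqref{tail}, each of the ranges $[0,1]$ and $[1,y/4]$ contributes at most $\Psi(r)/8$. Since $G_r$ is monotone, the range $[y/4,y]$ contributes at most $2^{y/8}2^{-y/4}\Psi(r)\le\Psi(r)/4$. Hence $\rP(B_1)\le\Psi(r)/2$.

\emph{Step 3: distant levels.} If $x\ge9y/8$ and $z\le x$, then $(x-y)/(x+z)\ge1/18$. Restricting \eqref{D} first to $[y/2,x]$, and then to the added atom at $1$, gives
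\begin{equation}\label{far}
D(x)\ge2m[y/2,x],\qquad D(x)\ge\frac{20V_0}{y+1},\qquad 9y/8\le x\le\infty .
\end{equation}
By the first bound, \eqref{m} and Lemma \ref{mono}(b), we have $D(x)/2\ge J(r_{y/2},r_x)$. Therefore
\[G_{r_x}(D(x)/2)\le\Psi(r_{y/2})\le2^{-y/2}\Psi(r).\]
By the second bound, $D(\infty)\le36(y+1)D(9y/8)$. So there are points $9y/8=z_0<\ldots<z_k=\infty$ with
\[D(z_j)\le2D(z_{j-1}),\qquad k\le1+\log_2(36(y+1)).\]
If $z_{j-1}\le x_i\le z_j$ and $\tau_i>D(x_i)$, then $\sigma_{r_{z_j}}>D(z_j)/2$. The event $L>D(\infty)$ implies the same inequality with $j=k$. As $y\ge16$, we conclude that $\rP(B_2)\le k2^{-y/2}\Psi(r)\le\Psi(r)/2$.
\end{proof}

\section{Continuous state life laws}

From now on, $\rP_n$ is a sequence of life laws satisfying \eqref{stand}. Any rescaling of time is included in $\rP_n$. We fix numbers $v_n>0$ such that, for
\[\psi_n(\lambda):=v_n\Psi_n(\lambda/n),\qquad 0\le\lambda\le n,\]
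the values $\psi_n(1)$ are bounded away from $0$ and $\infty$. One can always take $v_n=1/\Psi_n(1/n)$. By \eqref{dbl},
\begin{equation}\label{psib}
c(\lambda\wedge\lambda^2)\le\psi_n(\lambda)\le C(\lambda\vee\lambda^2),\qquad v_n\ge cn .
\end{equation}

\subsection{Mechanisms}

Let $\mathbb L$ be the space of pairs $x=(\ell,\mu)$, where $\ell\ge0$ and $\mu$ is a finite measure on $[0,\ell]$. The second coordinate carries the topology of weak convergence on $[0,\infty)$. Put $\|x\|:=\ell\vee|\mu|$. The sets $\{\|x\|\le K\}$ are compact. The rescaled life law is the measure
\[\Pi_n:=v_n\rP_n\Big(\Big(L,\ n^{-1}\sum\nolimits_{i=1}^N\delta_{\tau_i}\Big)\in\cdot\Big).\]

\begin{definition}
A \emph{mechanism} is a quadruple $(\kappa,a,b,\Pi)$, where $\kappa,a,b\ge0$ and $\Pi$ is a measure on $\mathbb L\setminus\{(0,0)\}$, such that
\[\Pi(\ell>\eps)<\infty\ \text{ for all }\eps>0,\qquad\int(|\mu|\wedge|\mu|^2)d\Pi<\infty,\qquad\int_{\|x\|\le1}\bar\mu\,d\Pi<\infty,\]
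and the function $\psi(\lambda):=\kappa\lambda+b\lambda^2+\int e_2(\lambda|\mu|)d\Pi$ is not identically zero.

The laws $\rP_n$ \emph{converge to this mechanism} if
\begin{description}
\item[\textup{(C1)}] $\psi_n(\lambda)\to\psi(\lambda)$ for all $\lambda\ge0$;
\item[\textup{(C2)}] $\int Fd\Pi_n\to\int Fd\Pi$ for all bounded continuous $F$ vanishing near $(0,0)$;
\item[\textup{(C3)}] $\int_{\|x\|\le\eps}\bar\mu\,d\Pi_n\to a+\int_{\|x\|\le\eps}\bar\mu\,d\Pi$ for all $\eps>0$ with $\Pi(\|x\|=\eps)=0$.
\end{description}
\end{definition}

Given (C2), it suffices to check (C3) for one such $\eps$. The measure $\Pi$ describes the lives which are macroscopic in length or in fertility. The numbers $a$ and $b$ describe all the other lives. In the setting of Corollary \ref{C1} they are the constants of \eqref{a} and \eqref{crit}.

For $0<\lambda\le\lambda'<\infty$, the analogues of $G$, $w$ and $J$ are
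\begin{gather*}
\hat G_\lambda(s):=\int\big(1-e^{-\lambda\mu(s,\infty)}\big)d\Pi,\qquad
\hat w(\lambda):=\inf\Big\{s>0:a\lambda+\int_0^s\hat G_\lambda(y)dy\le s\psi(\lambda)\Big\},\\
\hat J(\lambda,\lambda'):=\inf\{s>0:\hat G_{\lambda'}(s)\le\psi(\lambda)\}.
\end{gather*}
Here $\hat w$ and $\hat J$ are finite, because $\int_0^s\hat G_\lambda\le\int(s\wedge\lambda\bar\mu)d\Pi<\infty$ and $\hat G_\lambda(s)\le\Pi(\ell>s)\to0$ as $s\to\infty$. As in Lemma \ref{mono}(a), the function $\hat w$ is non-increasing.

\subsection{Thinning in the limit}

Let $np_n\to\theta\in(0,\infty)$, and let $\mathrm{Poi}(\mu)$ denote a Poisson point measure with intensity $\mu$. Define measures on pairs $(\ell,\eta)\in\mathbb L$ by
\[M_n:=v_n\rP_n((L,\eta_{p_n})\in\cdot),\qquad M:=b\theta^2\delta_{(0,2\delta_0)}+\int\rP((\ell,\mathrm{Poi}(\theta\mu))\in\cdot)\,d\Pi .\]
Fix $\eps>0$ with $\Pi(\ell=\eps)=0$, and put $E_\eps:=\{\ell>\eps\text{ or }|\eta|\ge2\}$. Let $\Lambda_n$ and $\Lambda$ be the images of $M_n$ and $M$, restricted to $\{\ell\le\eps,|\eta|=1\}$, under the map $(\ell,\delta_s)\mapsto s$.

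\begin{lemma}\label{thin}
If $\rP_n$ converges to $(\kappa,a,b,\Pi)$, then, weakly as finite measures,
\[M_n|_{E_\eps}\to M|_{E_\eps},\qquad s\Lambda_n(ds)\to a\theta\delta_0(ds)+s\Lambda(ds).\]
\end{lemma}

\begin{proof}
Take $\rho\in(0,\eps)$ with $\Pi(\|x\|=\rho)=0$, and split the lives according to whether $\|x\|>\rho$. On this set, $\Pi_n\to\Pi$ weakly. If $n\mu_n$ are point measures and $\mu_n\to\mu$, the $p_n$-thinning of $n\mu_n$ converges in law to $\mathrm{Poi}(\theta\mu)$. So the contributions of the lives with $\|x\|>\rho$ converge to the corresponding parts of $M|_{E_\eps}$ and $s\Lambda(ds)$.

By \eqref{two}, (C1) and convexity,
\[M_n(|\eta|\ge2)=np_n\psi_n'(np_n)-\psi_n(np_n)\to\theta\psi'(\theta)-\psi(\theta)=M(|\eta|\ge2).\]
Hence the mass given to $E_\eps$ by the lives with $\|x\|\le\rho$ tends to $b\theta^2$, as $n\to\infty$ and then $\rho\to0$. These lives have $L\le\rho$. They also have $Np_n\le\rho np_n$, so the proportion of this mass on $\{|\eta|\ge3\}$ is at most $\rho np_n$. This produces the atom at $(0,2\delta_0)$.

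By \eqref{one}, the same lives contribute to $s\Lambda_n(ds)$ a measure on $[0,\rho]$ of mass
\[np_n\int_{\|x\|\le\rho}(1-p_n)^{n|\mu|-1}\bar\mu\,d\Pi_n .\]
By (C3), this mass tends to $a\theta$ in the same iterated limit.
\end{proof}

\begin{lemma}\label{lsc}
If $\rP_n$ converges to a mechanism, then for $0<\lambda\le\lambda'$,
\[\liminf_nw_n(\tfrac\lambda n)\ge\hat w(\lambda),\qquad\liminf_nJ_n(\tfrac\lambda n,\tfrac{\lambda'}n)\ge\hat J(\lambda,\lambda'),\qquad\limsup_n\big(w_n(\tfrac\lambda n)+J_n(\tfrac\lambda n,1)\big)<\infty .\]
\end{lemma}

\begin{proof}
For $s>0$, Lemma \ref{thin} gives
\[v_n\rE_n(\sigma_{\lambda/n}\wedge s)\to a\lambda+\int_0^s\hat G_\lambda(y)dy,\qquad\liminf_nv_n\rP_n(\sigma_{\lambda'/n}>s)\ge\hat G_{\lambda'}(s).\]
If $s<\hat w(\lambda)$, the first limit exceeds $s\psi(\lambda)$. If $s<\hat J(\lambda,\lambda')$, the second exceeds $\psi(\lambda)$. This proves the two lower bounds. For large $s$, the first limit is less than $s\psi(\lambda)$, and $\limsup_nv_n\rP_n(L>s)\le\Pi(\ell\ge s)<\psi(\lambda)$. This proves the upper bound.
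\end{proof}

\section{Forests and their skeletons}

Represent each individual by a segment whose length is her life length. Attach its origin to the mother's segment, at the mother's age at that birth. The resulting \emph{family tree} $\cT$ is a real tree of height $T$, rooted at the birth of the progenitor. Under $\rP_n$, we place the mass $1/v_n$ at the end point of every segment. The \emph{forest} $\cF_n$ consists of $n$ independent such trees with their roots identified.

Convergence of trees always refers to the Gromov--Hausdorff--Prokhorov distance $d_{\rm GHP}$ between compact rooted metric spaces with finite measures. The space of these is Polish. A subset of it is relatively compact if and only if the diameters, the total masses and, for each $\delta>0$, the numbers of $\delta$-balls needed for a cover are bounded; see \cite{ADH}. A limit of real trees is a real tree \cite{EPW}.

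\subsection{Tightness}

The condition that governs the forests is
\begin{equation}\label{G}
\limsup_nV_n(\lambda/n)<\infty\ \text{ for all }\lambda>0,\qquad\lim_{\lambda\to\infty}\limsup_nV_n(\lambda/n)=0 .
\end{equation}

\begin{lemma}\label{equiv}
Condition \eqref{G} is equivalent to
\begin{equation}\label{GQ}
\limsup_nnQ_n(t)<\infty\ \text{ for all }t>0,\qquad\lim_{t\to\infty}\limsup_nnQ_n(t)=0 .
\end{equation}
It implies that \eqref{GQ} holds with $v_n\rP_n(L>t)$ in place of $nQ_n(t)$, and that \eqref{G} holds with $w_n$ in place of $V_n$.
\end{lemma}

\begin{proof}
By Propositions \ref{low} and \ref{up}, we may replace $V_n$ by $H_n$ in \eqref{G}. The inequality $H_n(\lambda/n)\le t$ is equivalent to $nQ_n(t)\le\lambda$, which proves the first statement. The others follow from \eqref{psib} and from two consequences of Lemma \ref{mono}(b): for $n\ge2\lambda$,
\begin{equation}\label{LV}
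v_n\rP_n(L>t)\le\psi_n(\lambda)\ \text{ if }t\ge V_n(\tfrac\lambda n),\qquad w_n(\tfrac\lambda n)\ln2\le V_n(\tfrac\lambda{2n}).
\end{equation}
\end{proof}

Suppose that individuals are marked independently, each with a probability depending on her own life. Call an individual \emph{red} if she or one of her descendants is marked, and let $p$ be the probability of being red. The red daughters form a $p$-thinning of all the daughters. As in \eqref{ext},
\begin{equation}\label{red}
\Psi(p)=\rP(\text{the progenitor is marked and has no red daughter}).
\end{equation}

\begin{lemma}\label{count}
For $K\ge1$, the probability that $\cF_n$ has more than $Kv_n$ individuals is at most $CK^{-1/2}$. If a property of a family tree, possibly with marks, has probability $\pi$, then
\[\rP(\text{at least $k$ individuals of $\cF_n$ found a family with this property})\le CK^{-1/2}+Kv_n\pi/k .\]
\end{lemma}

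\begin{proof}
Put $\lambda=K^{-1/2}$, and mark each individual with probability $\Psi_n(\lambda/n)$. By \eqref{red}, $p\le\lambda/n$, so the forest contains a mark with probability at most $\lambda$. Given a forest with more than $Kv_n$ individuals, this probability is at least $1-e^{-K\psi_n(\lambda)}\ge1-e^{-c}$. The first statement follows.

Now list the individuals of an infinite sequence of independent families in depth-first order. Their lives form an i.i.d.\ sequence, so each of them founds a family distributed as $\cT$. Apply Markov's inequality to the first $\lfloor Kv_n\rfloor$ individuals.
\end{proof}

\begin{proposition}\label{tight}
The forests $\cF_n$ are tight if and only if \eqref{G} holds.
\end{proposition}

\begin{proof}
The height of $\cF_n$ has distribution function $(1-Q_n(t))^n$. Tightness of the heights is thus equivalent to the second part of \eqref{GQ}. The number of trees higher than $t$ is binomial with mean $nQ_n(t)$, and their highest points are more than $2t$ apart. So tightness of the forests also implies the first part.

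Conversely, assume \eqref{G}. The heights are tight, and so are the masses, by Lemma \ref{count}. Fix $\delta>0$. Call an individual \emph{essential} if her own family satisfies $L>\delta$ or $T^*\le\delta<T$. By \eqref{ext} and Lemma \ref{equiv}, this has probability at most
\[\rP_n(L>\delta)+\Psi_n(Q_n(\delta))=O(1/v_n).\]
So the number of essential individuals is tight. The subtree spanned by the root and by their end points is a union of a tight number of paths of tight length.

It remains to see that this subtree is $2\delta$-dense. Every point of $\cF_n$ is within $\delta$ of the root or of the segment of an individual whose family has $T>\delta$. If that segment is longer than $\delta$, it lies in the subtree. In any case its origin lies in the subtree, because a finite family with $T>\delta$ has a member with $T^*\le\delta<T$.
\end{proof}

\subsection{Convergence of the skeletons}\label{sec:skel}

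Let $\rP_n$ converge to a mechanism. For each $\gamma\ge1$, fix $\eps=\eps(\gamma)\in(0,1/\gamma]$ with $\Pi(\ell=\eps)=0$. For large $n$, \emph{sample} each individual independently with probability $\gamma/v_n$. Mark her if she is sampled or has $L>\eps$. Let $p_n$ be the resulting probability of being red. By \eqref{red},
\[\psi_n(np_n)=\gamma\rP_n(L\le\eps,\eta_{p_n}=0)+v_n\rP_n(L>\eps,\eta_{p_n}=0).\]
The right side is bounded, hence so is $np_n$. The first term therefore tends to $\gamma$, and $np_n$ stays away from zero. By Lemma \ref{thin}, every limit point $\theta$ of $np_n$ satisfies
\begin{equation}\label{theta}
\psi(\theta)=\gamma+\int_{\ell>\eps}e^{-\theta|\mu|}d\Pi .
\end{equation}
This equation has only one root. Thus $np_n\to\theta$, and $\theta\to\infty$ as $\gamma\to\infty$.

A red individual is a \emph{link} if she is unmarked and has exactly one red daughter. Otherwise she is a \emph{node}. The \emph{skeleton} $\cS_n^\gamma$ is the subtree of $\cF_n$ spanned by the root and the end points of the nodes. It carries the mass $1/\gamma$ at the end point of each sampled individual.

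We now describe its limit $\cS^\gamma$. With $M$ and $\Lambda$ as in Lemma \ref{thin}, let
\[\nu:=M|_{E_\eps}\otimes\delta_0+\gamma\,\delta_{(0,0)}\otimes\delta_1 .\]
Draw $(\ell,\eta,\iota)$ from $\nu/|\nu|$, and independently draw $S\ge0$ with
\begin{equation}\label{S}
\rE(e^{-zS})=|\nu|\Big(|\nu|+a\theta z+\int(1-e^{-zs})\Lambda(ds)\Big)^{-1},\qquad z\ge0 .
\end{equation}
This is the law of a subordinator at an exponential time. A \emph{limb} is a segment of length $S+\ell$, with the mass $\iota/\gamma$ at its end. For each point $s$ of $\eta$, counted with multiplicity, a new independent limb is attached at distance $S+s$ from its origin. The tree $\cS^\gamma$ grows from a Poisson number of limbs, with mean $\theta$, attached at the root.

\begin{proposition}\label{skel}
The tree $\cS^\gamma$ has finitely many limbs, and $\cS_n^\gamma\to\cS^\gamma$ in law. The skeleton of a single red family converges to the tree grown from one limb.
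\end{proposition}

\begin{proof}
The number of red progenitors is asymptotically Poisson with mean $\theta$. The red individuals form a Galton--Watson forest. Starting from any of them, we pass a geometric number of links and reach a node. Let $S_n$ be the sum of the ages at which these links bear their red daughters. Record the node's life length, her ages at the red births, and the indicator of her being sampled. Then $\cS_n^\gamma$ is built from independent copies of $S_n$ and of this record, by the rule just described.

The record is independent of $S_n$. Its law is proportional to
\[\nu_n:=(1-\gamma/v_n)M_n|_{E_\eps}\otimes\delta_0+(\gamma/v_n)M_n\otimes\delta_1 .\]
Summing a geometric series gives
\[\rE(e^{-zS_n})=|\nu_n|\Big(|\nu_n|+(1-\gamma/v_n)\int(1-e^{-zs})\Lambda_n(ds)\Big)^{-1}.\]
Since $M_n/v_n\to\delta_{(0,0)}$, Lemma \ref{thin} shows that $\nu_n\to\nu$ and that $S_n\to S$ in law.

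Families are finite, so a node has on average at most one red daughter. By Fatou's lemma, the mean of $|\eta|$ under $\nu/|\nu|$ is at most one. Also $\nu(\eta=0)>0$, so $\cS^\gamma$ has finitely many limbs. For a fixed finite genealogy of limbs, the measured tree depends continuously on the lengths and attachment points. The convergence follows.
\end{proof}

\subsection{Basic approximation result}

\begin{proposition}\label{approx}
If $\rP_n$ converges to a mechanism and \eqref{G} holds, then for every $\zeta>0$,
\[\lim_{\gamma\to\infty}\limsup_n\rP\big(d_{\rm GHP}(\cF_n,\cS_n^\gamma)>\zeta\big)=0 .\]
For each fixed $t>0$, the same holds for the largest distance between one of the $n$ trees and its own skeleton, among the trees higher than $t$.
\end{proposition}

\begin{proof}
Fix $\delta>0$. Take $\gamma$ so large that $\eps\le\delta$ and $\theta>1$, and then $n$ so large that $p:=p_n\ge1/n$. Put
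\[R(t):=\rP_n(T>t,\text{ no mark in the family}),\qquad\pi(t):=\rP_n(T^*\le t<T,\text{ no mark in the family}),\]
\[A(ds):=\rE_n\Big((1-p)^{N-1}\sum\nolimits_{i=1}^N\delta_{\tau_i}(ds);\ L\le\eps\Big).\]
By the formula for $\Psi_n'$, and by \eqref{one} and \eqref{use},
\begin{equation}\label{A}
1-|A|\ge\Psi_n'(p)\ge\frac{\Psi_n(p)}p,\qquad\bar A\le(\eps\vee w_n(q))\frac{\Psi_n(q)}q\quad\text{for }0<q\le p .
\end{equation}

Let $t\ge\eps$. If a family has no mark and $T>t$, then $L\le\eps$, no daughter is red, and $T_i>t-\tau_i$ for some $i$. If moreover $T^*\le t$, then this $T_i$ is at most $t$. Summing over $i$, we see that both $(1-|A|)R(t)$ and $\pi(t)$ are bounded by
\[I(t):=\int(R(t-s)-R(t))A(ds).\]
Since $R$ is non-increasing,
\[\int_{t_0}^{t_0+\delta}I(t)dt\le\bar A\,R(t_0-\delta),\qquad t_0\ge\delta .\]
Taking $t_0=2\delta$, and $q=p$ in \eqref{A}, we obtain
\[R(3\delta)\le\delta^{-1}(\eps\vee w_n(p))Q_n(\delta).\]
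Now take $t_0=4\delta$, and $q=1/n$ in \eqref{A}, which gives $\bar A\le Cn/v_n$. It follows that for some $t_n\in[4\delta,5\delta]$,
\[v_n\pi(t_n)\le C\delta^{-2}\,nQ_n(\delta)\,(\eps\vee w_n(p_n)),\]
where $C$ does not depend on $\gamma$ or $n$. By Lemma \ref{equiv}, the right side tends to zero as $n\to\infty$ and then $\gamma\to\infty$.

By Lemma \ref{count}, with probability tending to one in this iterated limit, nobody founds a family without marks satisfying $T^*\le t_n<T$. Families being finite, nobody then founds a family without marks with $T>5\delta$. Every point of the forest is therefore within $5\delta$ of the root or of the segment of a red individual of its own tree. The segment of a node lies in the skeleton. The segment of a link has length at most $\eps$, and its origin lies in the skeleton. Hence the skeleton is $6\delta$-dense in the forest, and also tree by tree.

It remains to compare the measures. Condition on $\cF_n$, and partition it into $k$ Borel sets of diameter at most $\delta$, with masses $m_1,\ldots,m_k$. The skeleton mass $m_j'$ of the $j$-th set has mean $m_j$ and variance at most $m_j/\gamma$. Thus
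\[\rE\Big(\sum\nolimits_j|m_j'-m_j|\ \Big|\ \cF_n\Big)\le\Big(\gamma^{-1}k\sum\nolimits_jm_j\Big)^{1/2}.\]
By Proposition \ref{tight}, we may choose $k$ to be tight, and $\sum_jm_j$ is tight. The Prokhorov distance between the two measures is at most $\delta+\sum_j|m_j'-m_j|$. As $\delta$ is arbitrary, the first statement follows. The same estimate applies to each tree higher than $t$, and the number of such trees is tight.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{The extinction estimate and the limit theorems}

\begin{theorem}\label{T1}
For every life law satisfying \eqref{stand} and every $q\in(0,1)$,
\[\tfrac1{40}\,V(32q)\le H(q)\le720\,V(2^{-16}q).\]
\end{theorem}

Chains of unbounded length are needed even for binary Bellman--Harris processes. Let $N$ be $0$ or $2$ with equal probabilities. Independently, let $L=\tau_i$ be $1$ with probability $\eps$, and $0$ otherwise. Then $\Psi(q)=q^2/2$, the walking time vanishes on $[2\eps,1)$, and no jump exceeds $1$. However, $J(q,r)=1$ whenever $q^2\le\eps r$. For fixed $K\ge2$, the chain $q_i=\eps(32K)^{2^i}$ shows that $H(K\eps)\ge c\ln\ln(1/\eps)$ for small $\eps$.

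\begin{theorem}\label{T2}
Let $\rP_n$ be any sequence of life laws satisfying \eqref{stand}.
\begin{enumerate}
\item[\textup{(i)}] The forests $\cF_n$ are tight if and only if \eqref{G} holds.
\item[\textup{(ii)}] Under \eqref{G}, every subsequence contains a further one along which $\rP_n$ converges to a mechanism.
\item[\textup{(iii)}] Suppose that \eqref{G} holds and that $\rP_n$ converges to $(\kappa,a,b,\Pi)$. Then $\cF_n$ converges in law to a compact measured real tree $\cF$. The law of $\cF$ depends on the mechanism only: it is the limit of the laws of the trees $\cS^\gamma$ of Section \ref{sec:skel} as $\gamma\to\infty$.
\item[\textup{(iv)}] In the setting of \textup{(iii)}, let $e^{-u(t)}$, $t\ge0$, be the distribution function of the height of $\cF$. Then $u$ is finite on $(0,\infty)$, and there it satisfies, in the sense of distributions,
\begin{equation}\label{ueq}
au'(t)+\psi(u(t))=\int\Big(e^{-u(t)|\mu|}-1_{\{\ell\le t\}}e^{-\int u(t-s)\mu(ds)}\Big)d\Pi .
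\end{equation}
At each continuity point $t>0$ of $u$, we have $nQ_n(t)\to u(t)$. If moreover $u(t)>0$, then a single family tree conditioned on $T>t$ converges in law.
\end{enumerate}
\end{theorem}

By (i)--(iii), every limit of forests comes from a mechanism. The next theorem completes the classification.

\begin{theorem}\label{T3}
A mechanism is the limit of a sequence of life laws with tight forests if and only if
\begin{equation}\label{grey}
\int_1^\infty\hat w(\lambda)\frac{d\lambda}\lambda<\infty,\qquad\sum_{i=1}^\infty\hat J(\lambda_{i-1},\lambda_i)<\infty\ \text{ for every sequence with }\lambda_i\ge2\lambda_{i-1}>0 .
\end{equation}
\end{theorem}

If $a>0$ and $\Pi(\ell>0)=0$, then $\hat J=0$ and $\hat w(\lambda)=a\lambda/\psi(\lambda)$. In this case \eqref{grey} is Grey's condition $\int_1^\infty d\lambda/\psi(\lambda)<\infty$.

In general the series cannot be omitted, even when $b>0$. Take $\kappa=0$ and $a=b=1$. Let $\Pi$ give the weight $m_j$ to the life $(1/j,\lambda_j^{-1}\delta_{1/j})$, $j\ge1$, where $m_1=1$, $\lambda_j=2^jm_j$ and $m_{j+1}=4\lambda_j^2$. Then $\lambda^2\le\psi(\lambda)\le\lambda^2+\lambda$ and $\hat w(\lambda)\le2/\lambda$, so the integral converges. The series diverges, because $\hat J(\lambda_j,\lambda_{j+1})\ge1/(j+1)$.

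\begin{theorem}\label{T4}
Fix a life law satisfying \eqref{stand}. Let $\rP_n$ be obtained by dividing all ages by $c_n$, where the positive sequence $c_n$ varies regularly with index $\beta>0$. Suppose that $\rP_n$ converges to a mechanism with $a>0$ or $\Pi(\ell>0)>0$. Then \eqref{G} holds, so parts \textup{(iii)} and \textup{(iv)} of Theorem \ref{T2} apply. Moreover,
\[nQ(c_nt)\to ht^{-1/\beta},\qquad t>0,\]
where $h$ is the unique positive root of
\begin{equation}\label{heq}
\psi(h)=\frac{ah}\beta+\int\Big(e^{-h|\mu|}-1_{\{\ell\le1\}}\exp\Big\{-h\int(1-s)^{-1/\beta}\mu(ds)\Big\}\Big)d\Pi .
\end{equation}
\end{theorem}

If $\Pi$ is carried by the lives with $\ell=0$ or $\mu=0$, then \eqref{heq} reduces to $\psi(h)=ah/\beta+\Pi(\ell>1)$. Otherwise, the constant also depends on how the births are spread over a long life.

\subsection{Proof of Theorem \ref{T1}}

The upper bound is Proposition \ref{up}. The lower bound is Proposition \ref{low} applied at $32q$ if $32q<1$, and it is trivial otherwise. \qed

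\subsection{Proof of Theorem \ref{T2}}

Part (i) is Proposition \ref{tight}.

\begin{proof}[Proof of \textup{(ii)}]
Put $k_n(\lambda,y):=(1-\lambda/n)^{ny}-1+\lambda y$. Then
\[\psi_n(\lambda)=\kappa_n\lambda+\int\frac{k_n(\lambda,y)}{k_n(1,y)}\rho_n(dy),\qquad\kappa_n:=\frac{v_n}n(1-\rE_nN),\quad\rho_n(dy):=k_n(1,y)\Pi_n(|\mu|\in dy).\]
The measure $\rho_n$ is carried by $\{2/n,3/n,\ldots\}$, and $\kappa_n+|\rho_n|=\psi_n(1)$ is bounded. Pass to a subsequence along which $\kappa_n\to\kappa'$ and $\rho_n\to\rho$ weakly on $[0,\infty]$. If points $y_n$ of these grids tend to $y\in[0,\infty]$, the integrand at $y_n$ tends to $e_2(\lambda y)/e_2(y)$, read as $\lambda^2$ at $0$ and as $\lambda$ at $\infty$. Hence
\begin{equation}\label{LK}
\psi_n(\lambda)\to(\kappa'+\rho\{\infty\})\lambda+\rho\{0\}\lambda^2+\int_{(0,\infty)}e_2(\lambda y)\frac{\rho(dy)}{e_2(y)} .
\end{equation}

Since $|\rho_n|$ is bounded, $\limsup_n\Pi_n(|\mu|>y)$ is finite for $y>0$ and tends to zero as $y\to\infty$. By Lemma \ref{equiv}, the same is true of $\limsup_n\Pi_n(\ell>y)$. So the restrictions of $\Pi_n$ to each set $\{\|x\|\ge\eps\}$ are bounded and tight. A diagonal argument gives (C2). On $(0,\infty)$ we have $\Pi(|\mu|\in dy)=\rho(dy)/e_2(y)$. Therefore $|\mu|\wedge|\mu|^2$ is $\Pi$-integrable and \eqref{LK} is (C1). The limit is non-zero by \eqref{psib}.

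Finally, $(1-1/n)^{N-1}\ge1/e$ when $N\le n$. By \eqref{one} and \eqref{use},
\[\int_{\|x\|\le1}\bar\mu\,d\Pi_n\le e\,v_n\rE_n(\sigma_{1/n}\wedge1)\le e\,(1\vee w_n(1/n))\,\psi_n(1),\]
which is bounded. Fix $\eps\in(0,1)$ with $\Pi(\|x\|=\eps)=0$. Along a further subsequence, $\int_{\|x\|\le\eps}\bar\mu\,d\Pi_n$ has a finite limit. By (C2), this limit is at least $\int_{\|x\|\le\eps}\bar\mu\,d\Pi$. Defining $a$ as the difference gives (C3).
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
The laws of $\cF_n$ are tight. By Propositions \ref{skel} and \ref{approx}, the laws of $\cS^\gamma$ converge, as $\gamma\to\infty$, to any subsequential limit of them. So there is only one such limit, and it is determined by the mechanism.
\end{proof}

\begin{proof}[Proof of \textup{(iv)}]
The height is a Lipschitz function of a rooted tree. Hence $(1-Q_n(t))^n\to e^{-u(t)}$ at continuity points. By \eqref{GQ}, $u$ is finite on $(0,\infty)$, and $nQ_n(t)\to u(t)$ at its continuity points.

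\emph{The conditioned tree.} Let $F$ be a bounded Lipschitz function vanishing on the trees of height at most some $\delta>0$. Compare the sum of $F$ over the $n$ trees with its sum over their skeletons. By Proposition \ref{approx}, the difference tends to zero in probability as $n\to\infty$ and then $\gamma\to\infty$. It also tends to zero in mean, since it is dominated by a multiple of a binomial variable with bounded mean $nQ_n(\delta)$. For fixed $\gamma$, the mean of the second sum converges by Proposition \ref{skel}. Thus $n\rE_nF(\cT)$ converges.

Approximate $1_{\{T>t\}}$ from above and below by Lipschitz functions of the height. We see that $n\rE_n(F(\cT);T>t)$ converges for every bounded Lipschitz $F$, provided $u$ is continuous at $t$. If $u(t)>0$, the conditional laws given $T>t$ are also tight. Indeed, they are the laws of the first tree in $\cF_n$ higher than $t$, given that there is one, and this event has probability bounded away from zero. Hence these laws converge.

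\emph{The equation.} Suppose first that $u$ vanishes on $(0,\infty)$. Then $H_n(\lambda/n)\to0$, and so $V_n(\lambda/n)\to0$, for every $\lambda>0$. By \eqref{LV} and Lemma \ref{lsc}, we get $\Pi(\ell>0)=0$ and $\hat w=0$. Since $\hat w(\lambda)\ge a\lambda/\psi(\lambda)$, this shows that
\begin{equation}\label{zero}
u\equiv0\quad\text{implies}\quad a=0\ \text{ and }\ \Pi(\ell>0)=0 .
\end{equation}
Equation \eqref{ueq} is trivial in this case.

Otherwise, let $\phi\ge0$ be continuous with compact support in $(2\eps,\infty)$, where $\eps>0$ and $\Pi(\ell=\eps)=0$. Put $\Phi(t):=\int_0^t\phi$. By \eqref{ext},
\begin{equation}\label{weak}
\int\phi(t)\psi_n(nQ_n(t))dt=v_n\rE_n(\Phi(T)-\Phi(T^*)).
\end{equation}
The left side tends to $\int\phi(t)\psi(u(t))dt$.

Let $\delta\in(0,\eps)$ be a continuity point of $u$ with $\theta:=u(\delta)>0$. Retain the daughters with $T_i>\delta$. This is a thinning with $p_n=Q_n(\delta)$ and $np_n\to\theta$. Given $L$ and the retained ages, the retained $T_i$ are i.i.d. Their law converges to the law with tail $u(t\vee\delta)/\theta$.

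Let $T'$ be the maximum of $L$ and of the retained $\tau_i+T_i$. Discarding the other daughters does not change $\Phi(T^*)$, and $L\le T'\le T\le T'\vee(L+\delta)$. Replacing $T$ by $T'$ thus changes the right side of \eqref{weak} by at most $\delta v_n\rP_n(L>\eps)\sup\phi\le C\delta$.

After this replacement we apply Lemma \ref{thin}. On $E_\eps$, the difference $\Phi(T')-\Phi(T^*)$ is a bounded continuous function of $L$, the retained ages and the retained $T_i$. Outside $E_\eps$ it vanishes unless $\eta=\delta_s$, and it then equals $\Phi(T_i+s)-\Phi(T_i)$. The quotient $(\Phi(y+s)-\Phi(y))/s$ is bounded and continuous, with value $\phi(y)$ at $s=0$. The atom $a\theta\delta_0$ therefore contributes $-a\int\phi\,du$ to the limit, while the atom of $M$ at $(0,2\delta_0)$ contributes nothing. In the Poisson part of $M$, the probability of $\{T^*\le t<T'\}$ is a difference of two void probabilities. The limit is thus
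\[-a\int\phi\,du+\int\phi(t)\int\Big(e^{-u(t)|\mu|}-1_{\{\ell\le t\}}e^{-\int u((t-s)\vee\delta)\mu(ds)}\Big)d\Pi\,dt .\]
Letting $\delta\downarrow0$ and using monotone convergence gives \eqref{ueq}.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Necessity follows from \eqref{G}, Lemma \ref{lsc} and Fatou's lemma. The integral in \eqref{grey} is at most $\limsup_nV_n(1/n)$, and every partial sum of the series is at most $\limsup_nV_n(\lambda_0/n)$.

For sufficiency, let $\Pi^{(n)}$ be the restriction of $\Pi$ to $\{\|x\|>\eps_n\}$, where $\eps_n\to0$ so slowly that $|\Pi^{(n)}|=o(n)$. Put $b_n:=b+\frac12\int_{\|x\|\le\eps_n}|\mu|^2d\Pi$. Define $v_n\rP_n$ as the sum of the following four measures, with $v_n$ its total mass:
\begin{itemize}
\item with weight $\Pi^{(n)}(d\ell,d\mu)$, a life of length $\ell$ with births at the points of $\mathrm{Poi}(n\mu)$;
\item with weight $b_nn^2$, a life with $L=0$ and $N=2$;
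\item with weight $an^2$, a life with $N=1$ and $L=\tau_1=1/n$;
\item with weight $b_nn^2+\kappa n+n\int|\mu|d\Pi^{(n)}$, a life with $L=N=0$.
\end{itemize}
A direct calculation gives
\[\psi_n(\lambda)=(\kappa+|\Pi^{(n)}|/n)\lambda+b_n\lambda^2+\int e_2(\lambda|\mu|)d\Pi^{(n)} .\]
Hence (C1) holds, and $\psi_n\ge\psi$ because $e_2(y)\le y^2/2$. Also \eqref{stand} holds, since $\psi_n'(0)\ge0$ and $\psi_n(n)>0$.

To check (C2), let $F$ vanish on $\{\|x\|\le2\rho\}$. For large $n$ only the first kind of life matters. The part of $\Pi^{(n)}$ on $\{\|x\|>\rho\}$ gives $\int Fd\Pi$ in the limit, by the law of large numbers. The rest gives $O(|\Pi^{(n)}|/n)$, by Chebyshev's inequality. In (C3), the third kind of life gives $a$. The first kind gives $\int_{\|x\|\le\eps}\bar\mu\,d\Pi$ in the limit, by dominated convergence with the bound $\bar\mu\wedge\eps^2$.

It remains to prove \eqref{G}. For $0<\lambda<n$ and $s>0$,
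\[v_n\rP_n(\sigma_{\lambda/n}>s)\le\hat G_\lambda(s)+an\lambda1_{\{s<1/n\}}.\]
Also $v_n\rP_n(L>s)\le\Pi(\ell>s)$ for $s\ge1/n$. Since $\psi_n\ge\psi$, it follows for $\lambda\le\lambda'<n$ that
\[w_n(\tfrac\lambda n)\le\hat w(\lambda),\qquad J_n(\tfrac\lambda n,\tfrac{\lambda'}n)\le\hat J(\lambda,\lambda')+\tfrac1n,\qquad J_n(\tfrac\lambda n,1)\le j(\lambda)+\tfrac1n,\]
where $j(\lambda):=\inf\{s>0:\Pi(\ell>s)\le\psi(\lambda)\}$. A chain in $[\lambda/n,1]$ has at most $\log_2(n/\lambda)$ steps. Therefore
\[\limsup_nV_n(\lambda/n)\le\int_\lambda^\infty\hat w(y)\frac{dy}y+j(\lambda)+\sup\sum_i\hat J(\lambda_{i-1},\lambda_i),\]
where the supremum is over finite sequences with $\lambda_0\ge\lambda$ and $\lambda_i\ge2\lambda_{i-1}$.

The first two terms tend to zero as $\lambda\to\infty$. So does the third: otherwise we could concatenate infinitely many finite sequences, with sums bounded away from zero, and contradict \eqref{grey}. This proves the second part of \eqref{G}. The first part follows from it by Lemma \ref{mono}(c) and the last bound of Lemma \ref{lsc}. \qed

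\subsection{Proof of Theorem \ref{T4}}

By Lemma \ref{lsc}, we have $w(1/n)+J(1/n,1)\le Cc_n$. Iterate Lemma \ref{mono}(c), and use monotonicity and Potter's bounds \cite{BGT}. This gives
\[V(q)\le C\sum_{k\ge0:\ 2^kq<1}c_{\lceil2^{-k}/q\rceil}\le C\,c_{\lceil1/q\rceil}.\]
Since $V_n=V/c_n$, we get $\limsup_nV_n(\lambda/n)\le C\lambda^{-\beta}$, which is \eqref{G}.

Fix $k>0$, and compare the indices $n$ and $n'=\lfloor kn\rfloor$. Since $c_{n'}/c_n\to k^\beta$, we have $u(t)=ku(k^\beta t)$ whenever both arguments are continuity points. Hence $u(t)=ht^{-1/\beta}$, and $h>0$ by \eqref{zero}.

By (C1), the ratio $v_{n'}/v_n$ tends to $g:=\psi(1)/\psi(1/k)$. Put $t=k^\beta$. Let $\Pi'$ be the image of $\Pi$ under the map which divides all ages by $t$ and multiplies the birth measure by $1/k$. Comparing (C1)--(C3) at $n$ and $n'$ yields
\begin{equation}\label{scale}
\psi(\lambda)=g\psi(\lambda/k),\qquad\Pi=g\Pi',\qquad a=\frac{ga}{kt}.
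\end{equation}
Since $u(t)=h/k$ and $u'(t)=-h/(\beta kt)$, each term of \eqref{ueq} at time $t$ is $1/g$ times the same term at time $1$. As $u$ is smooth, \eqref{ueq} holds for almost every $t$. It therefore holds at $t=1$, where it is \eqref{heq}.

To prove uniqueness, suppose first that $\Pi(\ell>0)=0$. Then $a>0$, so \eqref{scale} gives $g=k^{1+\beta}$ and $\psi(\lambda)=\psi(1)\lambda^{1+\beta}$. The equation $\psi(h)=ah/\beta$ has one positive root.

Otherwise $\Pi(\ell>1)>0$, by \eqref{scale}. The integrand in \eqref{heq} lies in $[0,1]$, and it is at most $Ch\bar\mu$ when $\ell\le1/2$. So the integral is finite for every $h>0$. The left side of \eqref{heq} minus the right side equals
\[\Big(\kappa-\frac a\beta\Big)h+bh^2+\int\Big(1_{\{\ell\le1\}}e^{-h\int(1-s)^{-1/\beta}\mu(ds)}-1+h|\mu|\Big)d\Pi ,\]
which is convex in $h>0$. It is at most $\psi(h)-\int_{\ell>1}e^{-h|\mu|}d\Pi$, and so it is negative for small $h$. Such a function has at most one positive zero. \qed

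\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{C1}]
Here $c_n=n$, $v_n=n^2$ and $\Psi(q)\sim bq^2$ as $q\to0$. Since $\rE(\sigma_q)\le aq$, we have $w(q)\le aq/\Psi(q)=O(1/q)$. Further, $J(q,1)=O(1/q)$ if and only if $t^2\rP(L>t)$ is bounded. By parts (b) and (c) of Lemma \ref{mono}, this is equivalent to $V(q)=O(1/q)$, and hence to \eqref{G}.

For every $\eps>0$, we have $n^2\rP(N>\eps n)\to0$ and
\[\int_{\|x\|\le\eps}\bar\mu\,d\Pi_n=\rE(\tau_1+\ldots+\tau_N;\ L\vee N\le\eps n)\to a .\]
So every subsequential limit of $\rP_n$ has the form $(0,a,b,\Pi)$, with $\Pi$ carried by $\{\mu=0\}$. If $t^2\rP(L>t)\to0$, then $\rP_n$ converges to $(0,a,b,0)$. The Galton--Watson process with $L=\tau_i=a$ has the same mechanism, and therefore the same limiting forest. For this forest, $u(t)=a/(bt)$ by Theorem \ref{T4}.

Conversely, suppose that $\cF_n$ converges to this forest. For every subsequential mechanism, \eqref{ueq} gives $\Pi(\ell>t)=au'(t)+bu^2(t)=0$ for almost all $t>0$. Thus $\Pi=0$, and $n^2\rP(L>n)\to0$ by Theorem \ref{T2}(ii).
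\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Take $c_n=n$ and $v_n=1/\rP(L>n)$. Let $\Pi$ be the image of $\alpha\ell^{-1-\alpha}d\ell$ under the map $\ell\mapsto(\ell,m^{-1}1_{[0,\ell]}(s)ds)$. For fixed $\rho>0$, the probability of more than $2\rho n/m$ renewals by time $\rho n$ is exponentially small in $n$. Together with the law of large numbers for the renewal process, this gives (C2).

In particular, $v_n\rP(N>yn)\to(my)^{-\alpha}$ for $y>0$. Since $\rE(N)=1$, Karamata's theorem \cite{BGT} gives (C1) with $\kappa=b=0$. Moreover, $\rE(\tau_1+\ldots+\tau_N\mid L)\le CL(1+L)$. By the same theorem, $\limsup_n\int_{\|x\|\le\eps}\bar\mu\,d\Pi_n\le C\eps^{2-\alpha}$. So $\rP_n$ converges to $(0,0,0,\Pi)$, and Theorem \ref{T4} applies with $\beta=1$.

With $k=h/m$, equation \eqref{heq} becomes
\[\int_0^\infty\big(1_{\{\ell<1\}}(1-\ell)^k-1+k\ell\big)\alpha\ell^{-1-\alpha}d\ell=0 .\]
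For $k=\alpha-1$, the integral over $(\eps,\infty)$ equals $\eps^{-\alpha}((1-\eps)^\alpha-1+\alpha\eps)$, which tends to zero with $\eps$. Hence $h=(\alpha-1)m$.
\end{proof}

\end{document}
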